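\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\ord}{ord}
\newcommand{\KK}{\mathbb{K}}

\title{\sffamily\bfseries Rational curves on Fermat surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field and let $F_N \subseteq \mathbb{P}^3_k$ be the Fermat surface
\[
x_1^N + x_2^N + x_3^N + x_4^N = 0.
\]
It contains $3N^2$ \emph{standard lines}: the lines $x_1 = \eta x_2$, $x_3 = \tilde\eta x_4$ with $\eta^N = \tilde\eta^N = -1$, and their images under permutations of the coordinates. Green \cite{Green} proved that in characteristic $0$ and for $N > 8$ there are no other rational curves on $F_N$; see also \cite{Voloch}.

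From now on $k$ has characteristic $p > 0$, the degree $N$ is prime to $p$, and $q$ denotes a power of $p$. Green's theorem then fails in two ways. First, Shioda and Katsura \cite{SK} proved that for $N \geq 4$ the surface $F_N$ is unirational if and only if $N \mid q + 1$ for some $q$. Second, let $Q > 1$ be the least power of $p$ with $Q \equiv 1 \bmod N$. Then $F_N$ has the rational self-map
\[
\phi_{12}(x) = \left(x_1^Q : x_2^Q : x_3 \Delta^{(Q - 1)/N} : x_4 \Delta^{(Q - 1)/N}\right), \qquad \Delta = x_1^N + x_2^N,
\]
and similarly a \emph{partial Frobenius map} $\phi_{ij}$ for each of the six pairs of coordinates. Applying these maps to standard lines gives rational curves of unbounded degree on every $F_N$. Curves that come from Frobenius in this way are well known, see \cite{BT, CD, Church}. The problem is to decide whether there are any others.

We need one more family of curves. For $q > 2$ and $\rho \in \mathbb{F}_q \setminus \{0, 1\}$ the formula
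\begin{align}
\label{eSpecial}
(x_1^N : x_2^N : x_3^N : x_4^N) = \left(\frac{\tau^{q + 1}}{\rho} : \frac{(\tau - 1)^{q + 1}}{1 - \rho} : \frac{(\tau - \rho)^{q + 1}}{\rho(\rho - 1)} : -1\right),
\end{align}
with $\tau$ a parameter, defines a curve on $F_N$. It lies over the plane curve of Ballico and Hefez \cite{BH}. We call its irreducible components \emph{special curves}. Their geometric genus is
\[
1 + \delta^2(\delta - 2), \qquad \text{where } \delta = N/\gcd(N, q + 1).
\]
Our main theorem solves the problem for all large $N$, in every characteristic.

\begin{theorem}
\label{tMain}
For every integer $g \geq 0$ there is a number $N_0(g)$, independent of $p$ and $k$, with the following property. Suppose that $N \geq N_0(g)$ and that $F_N$ is not unirational. Then every irreducible curve on $F_N$ of geometric genus at most $g$ is the birational image of a standard line or of a special curve under a (possibly empty) composition of partial Frobenius maps.
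\end{theorem}

So on a non-unirational Fermat surface of large degree, every rational curve comes from a standard line. Such a surface contains a curve of geometric genus one if and only if $N \mid 2(q + 1)$ for some $q$. If $p \equiv 1 \bmod N$ and $N$ is large in terms of $g$, then no curve has geometric genus between $1$ and $g$, although the rational curves are Zariski dense.

We will derive Theorem \ref{tMain} by descent from the following result.

\begin{theorem}
\label{tSep}
For every $g \geq 0$ there is a number $N_1(g)$, independent of $p$ and $k$, with the following property. Let $N \geq N_1(g)$ and let $K$ be a function field in one variable over $k$ of genus at most $g$. Let $x \in F_N(K)$ be a point with non-zero coordinates such that $x_i/x_j \notin K^p$ for all $i \neq j$. Then $N \mid q + 1$ for some $q$, or $x$ lies on a special curve.
\end{theorem}

\begin{corollary}
\label{cKP}
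Let $N \geq N_1(0)$. The equation $x^N + y^N + z^N = 1$ has a solution in $k(t)^\ast$ with $x, y, z, x/y, x/z, y/z \notin k(t^p)$ if and only if $N \mid q + 1$ for some $q$.
\end{corollary}

The closest earlier result is due to Koymans and Pagano \cite{KP}. They proved that there is no such solution in $\mathbb{F}_p(t)$ if $p > 480$ and $N$ divides none of the integers $a + bq$ with $0 < a, b \leq 480$. For large $N$, Corollary \ref{cKP} removes the condition on $p$ and replaces the bound $480$ for $a$ and $b$ by the optimal value $1$. We argue by contradiction and do not obtain explicit values for $N_0$ and $N_1$. Small degrees therefore remain open, and we do not classify the curves in the unirational case.

Section \ref{sHeights} collects the facts on heights that we need. Section \ref{sSep} contains the proof of Theorem \ref{tSep}. As in \cite{KP}, we differentiate once to expose a $q$-th power and read off a congruence $a + bq \equiv 0 \bmod N$ from the multiplicities of zeros. Counting ramification leaves six pairs $(a, b)$, and the main work is to deal with the five pairs other than $(1, 1)$. For this we borrow the language of small functions from the study of meromorphic functions sharing four values \cite{Gundersen}, and we adapt Eremenko's approach to Malmquist's theorem \cite{E1, E2}. Theorem \ref{tMain} and Corollary \ref{cKP} are deduced in Section \ref{sMain}. The descent there is of the kind used by Church \cite{Church} for product-quotient surfaces.

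\section{Heights and small functions}
\label{sHeights}
Let $K$ be a function field in one variable over $k$ of genus at most $g$. For $f_0, \ldots, f_r \in K$, not all zero, we put
\[
H(f_0 : \ldots : f_r) = -\sum_P \min_i \ord_P f_i,
\]
where $P$ runs over the places of $K$. We write $H(f) = H(1 : f)$. For $f \neq 0$ this is the degree of the pole divisor $(f)_\infty$, and also the degree of the divisor of zeros. The first lemma is standard; part 2) is Mason's inequality \cite{Mason}.

\begin{lemma}
\label{lMason}
1) Let $f_1, \ldots, f_r \in K^\ast$, not all in $K^p$. Let $\Sigma$ be the set of places $P$ with $p \nmid \ord_P f_i$ for some $i$. Then $H(df_1/f_1 : \ldots : df_r/f_r) \leq 2g + |\Sigma|$. \\
2) If $f \notin K^p$ and $\Sigma$ is the set attached in 1) to $f$ and $1 - f$, then $H(f) \leq 2g + |\Sigma|$. \\
3) If $f \notin K^p$ and $c_1, \ldots, c_r \in k$ are distinct, then $\prod_i (f - c_i)$ has at most $2H(f) + 2g$ multiple zeros and at least $(r - 4)H(f) - 4g$ simple zeros.
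\end{lemma}

\begin{proof}
The differentials in 1) have at most simple poles, and only in $\Sigma$. This gives 1), and 2) is a special case. For 3), note that $df$ has at most $2H(f) + 2g$ zeros counted with multiplicity. A zero of $f - c_i$ of order $e \geq 2$ is a zero of $df$ of order at least $e - 1 \geq e/2$.
\end{proof}

\begin{lemma}
\label{lPowers}
Let $N \geq 4$ be prime to $p$ and let $T$ be a finite set of places. Let $f \in K \setminus \{0, 1\}$ and suppose that $N$ divides $\ord_P f$ and $\ord_P(1 - f)$ for all $P \notin T$. Then $f$ takes one of the values $0, 1, \infty$ at no more than $3(2g + |T|)/(N - 3)$ places outside $T$.
\end{lemma}

\begin{proof}
We may assume that $f$ is not constant, and after taking $p$-th roots that $f \notin K^p$. The number of places in question is at most $3H(f)/N$. Lemma \ref{lMason} gives $H(f) \leq 2g + |T| + 3H(f)/N$, and the bound follows.
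\end{proof}

In particular, if $N > 6g + 3$ and two or three $N$-th powers in $K^\ast$ satisfy a linear relation with coefficients in $k^\ast$, then they are proportional over $k$.

We will work with a sequence of fields $K$ of genus at most $g$, each with its own $k$ and $p$. We fix a non-principal ultrafilter on the index set and omit the index from the notation. Limits are taken along the ultrafilter, and assertions are meant to hold for almost all indices. Implied constants do not depend on the index. An element of the ultraproduct $\KK$ of the fields $K$ is simply called a function.

By Riemann--Roch there is $t \in K$ with a single pole, whose order is prime to $p$ and at most $2g + 2$. Write $f' = df/dt$. We have $\sum_P |\ord_P dt| \ll 1$ and
\begin{align}
\label{eDer}
\ord_P f' \geq \ord_P f - 1 - \ord_P dt,
\end{align}
with equality if $p \nmid \ord_P f$. If $\ord_P dt = 0$ and $f$ is regular at $P$, then so is $f'$. Hence $H(f') \leq 2H(f) + O(1)$.

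Suppose that we are also given numbers $M \to \infty$. We call a function $f$ \emph{small} if $H(f) = o(M)$. The small functions form a field $\KK_0$, which is stable under differentiation and algebraically closed in $\KK$. We will often use that \emph{a small function that vanishes at $\gg M$ places is zero}. The next lemma is a version of Malmquist's theorem, compare \cite{E1, E2}.

\begin{lemma}
\label{lMalmquist}
Let $\zeta$ be a function with $H(\zeta) \gg M$, and let $\varphi$ be a function that is algebraic over $\KK_0(\zeta)$. Suppose that $(\varphi)_\infty \leq 3(\zeta)_\infty + D$ for an effective divisor $D$ of degree $o(M)$. Let $v$ be a valuation of a finite extension of $\KK_0(\zeta)$ that is trivial on $\KK_0$. Then every conjugate $\tilde\varphi$ of $\varphi$ in this extension satisfies $v(\tilde\varphi) \geq 3\min(0, v(\zeta))$.
\end{lemma}

\begin{proof}
The function $\zeta$ is transcendental over $\KK_0$. Let $\Phi \in \KK_0[X, Y]$ be irreducible with $\Phi(\zeta, \varphi) = 0$, and put $s = \deg_Y \Phi$. Give $X$ and $Y$ the weights $1$ and $3$, and let $e \geq 3s$ be the weighted degree of $\Phi$. If $e = 3s$, then up to a scalar $\Phi = Y^s + \sum_{i \geq 1} C_i(X) Y^{s - i}$ with $\deg C_i \leq 3i$, and the lemma follows.

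Suppose that $e > 3s$. Let $V_r \subseteq \KK_0[\zeta, \varphi]$ be the image of the space of polynomials of weighted degree at most $r$. Then $\dim V_r = er/3 + O(1)$ as $r \to \infty$, so we can fix $r$ with $\dim V_r > s(r + 1)$. Choose a constant $c$ at which the coefficient of $Y^s$ in $\Phi$ does not vanish. The quotient of $\KK_0[\zeta, \varphi]$ by $(\zeta - c)^{r + 1}$ has dimension $s(r + 1)$. So there is a non-zero $f \in V_r$ of the form $f = (\zeta - c)^{r + 1} f_1$ with $f_1 \in \KK_0[\zeta, \varphi]$.

Counted with multiplicity, $f_1$ has only $o(M)$ poles away from the poles of $\zeta$. Hence $f$ has at least $(r + 1)H(\zeta) - o(M)$ zeros. Since $f \in V_r$, it has at most $rH(\zeta) + o(M)$ poles. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{tSep}}
\label{sSep}
Suppose that Theorem \ref{tSep} fails for some $g$. Then there is a sequence of counterexamples $x \in F_N(K)$ with $N \to \infty$, to which we apply the conventions of Section \ref{sHeights}. Unless stated otherwise, $(i, j, l)$ is a permutation of $(1, 2, 3)$.

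For $\beta \in K \setminus \{0, 1\}$ we write $(\beta_1, \beta_2, \beta_3) = (0, 1, \beta)$ and $\beta_i^\ast = (\beta_i - \beta_j)(\beta_i - \beta_l)$. Lagrange interpolation gives
\begin{align}
\label{eLagrange}
\sum_{i = 1}^3 \frac{X - \beta_i}{\beta_i^\ast} = 0, \qquad \sum_{i = 1}^3 \frac{(X - \beta_i)(Y - \beta_i)}{\beta_i^\ast} = 1.
\end{align}
It follows that
\begin{align}
\label{eSolve}
\sum_i y_i = 0, \quad \sum_i \beta_i y_i = -1 \quad \Longrightarrow \quad y_i = \frac{z - \beta_i}{\beta_i^\ast} \text{ with } z = \beta y_1.
\end{align}

Put $u_i = -(x_i/x_4)^N$ and $\lambda_i = u_i'/u_i$. Then $\sum u_i = 1$ and $\sum \lambda_i u_i = 0$. By hypothesis the $\lambda_i$ are non-zero and distinct. Define
\begin{align}
\label{eTau}
M = H(\lambda_1 : \lambda_2 : \lambda_3), \qquad \tau = \frac{\lambda_2}{\lambda_2 - \lambda_1}, \qquad \rho = \frac{\lambda_2(\lambda_3 - \lambda_1)}{\lambda_3(\lambda_2 - \lambda_1)}.
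\end{align}
Then $H(\tau) \leq M$, $H(\rho) \leq 2M$ and $\rho \neq 0, 1$, and $\lambda_i(\tau - \rho_i)$ is non-zero and independent of $i$. Applying (\ref{eSolve}) to $y_i = u_i/(\tau - \rho_i)$, we find $z \in K$ with
\begin{align}
\label{eParam}
u_i = \frac{(\tau - \rho_i)(z - \rho_i)}{\rho_i^\ast}.
\end{align}
If $z$ and $\rho$ were both constant, then $1, u_1, u_2$ would be linearly dependent over $k$, which Lemma \ref{lPowers} rules out. From now on $q$ is the largest power of $p$ with $z, \rho \in K^q$, and we write
\[
z = \zeta^q, \qquad \rho = \alpha^q.
\]
At least one of $\zeta$ and $\zeta/\alpha$ is not in $K^p$.

\begin{lemma}
\label{lq}
We have $q \gg N$.
\end{lemma}

\begin{proof}
Put $U = H(1 : u_1 : u_2 : u_3)$, so that $U \geq N$. The $u_i$ have at most $4U/N$ distinct zeros and poles, so $M \ll U/N$ by Lemma \ref{lMason}. By (\ref{eParam}) the functions $\zeta - \alpha_i$ have $O(U/N)$ distinct zeros and poles. Mason's inequality for $\zeta$ or $\zeta/\alpha$ gives $H(\zeta) \ll U/N$. Using (\ref{eParam}) again, we get $U \ll M + qH(\zeta) \ll qU/N$.
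\end{proof}

In particular $q \to \infty$. Hence $z' = \rho' = 0$ and
\[
\lambda_i = \frac{\tau'}{\tau - \rho_i}, \qquad \tau' \neq 0.
\]
Let $T$ be the set of places where $\alpha$ takes one of the values $0, 1, \infty$. Then $|T| \leq 3H(\alpha) \leq 6M/q$. For $P \notin T$ and $i \leq 3$, let $m_i \geq 0$ and $n_i \geq 0$ be the orders of vanishing of $\tau - \rho_i$ and $\zeta - \alpha_i$ at $P$. Let $m_4 \geq 0$ and $n_4 \geq 0$ be the orders of the poles of $\tau$ and $\zeta$ at $P$. At most one of the four $m_i$ is positive, and likewise for the $n_i$. We put $m(P) = m_1 + \dots + m_4$ and $n(P) = n_1 + \dots + n_4$.

This construction is symmetric in the four coordinates. Indeed, put $\rho_4 = \infty$. The configuration $(\rho_1, \ldots, \rho_4, \tau)$ is projectively equivalent to $(x_1'/x_1, \ldots, x_4'/x_4, \infty)$. By (\ref{eParam}), the $x_i^N$ are proportional to the residues at $\rho_1, \ldots, \rho_4$ of
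\[
\frac{(X - \tau)(X - z)}{X(X - 1)(X - \rho)} \, dX.
\]
So permuting the coordinates applies to $\tau$ and $z$ the M\"obius transformation that brings the permuted $\rho_i$ back to standard position. This preserves $M$, $q$ and $T$, permutes the pairs $(m_i, n_i)$, and changes $H(\zeta)$ by $O(H(\alpha))$. It also preserves the condition ``$z = \tau^q$ and $\rho \in \mathbb{F}_q$''.

\begin{lemma}
\label{lCount}
1) For $P \notin T$ and $1 \leq i \leq 4$ we have $m_i + qn_i \equiv 0 \bmod N$. \\
2) We have $\sum_{P \notin T} m(P) \leq 2M - H(\rho)$. \\
3) There are at least $M - |T| - 2g$ places $P \notin T$ with $p \nmid m(P)$. \\
4) We have $H(\zeta) \ll M + 1$.
\end{lemma}

\begin{proof}
For $P \notin T$ we have $\ord_P u_i = (m_i + qn_i) - (m_4 + qn_4)$. So the four numbers $m_i + qn_i$ are congruent modulo $N$. At least one of them is zero, which proves 1). The same formula and part 1) of Lemma \ref{lMason} give 3).

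For 2), scale $(\lambda_1, \lambda_2, \lambda_3)$ so that its minimal order at $P$ is zero. If $m_i > 0$ with $i \leq 3$, then $\lambda_j$ and $\lambda_l$ vanish to order $m_i$. If $m_4 > 0$, then the differences $\lambda_i - \lambda_j$ vanish to order $m_4$. In both cases the two quadratic forms in the definition of $\rho$ vanish to order at least $m(P)$. Summing over $P$ gives 2).

For 4), let $f \in \{\zeta, \zeta/\alpha\}$ with $f \notin K^p$. Consider the places outside $T$ where $f$ takes one of the values $0, 1, \infty$. At most $2M$ of them have $m(P) > 0$. The others have $n(P) \geq N$ by 1), so there are at most $3H(f)/N$ of them. Now apply Mason's inequality to $f$.
\end{proof}

We write
\[
\mu_i = \frac{\zeta' - \alpha_i'}{\zeta - \alpha_i}.
\]

\begin{lemma}
\label{lSpecial}
Let $a, b$ be integers, not both divisible by $p$. It is impossible that $\alpha' = 0$ and $a\mu_i = b\lambda_i$ for $i = 1, 2, 3$.
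\end{lemma}

\begin{proof}
If $\alpha' = 0$, then $\zeta' \neq 0$. Since also $\tau' \neq 0$, the equations give $\zeta - \alpha_i = c(\tau - \rho_i)$ with $c \in K$ independent of $i$. Comparing $i = 1$ and $i = 2$ we get $c = 1$. Hence $\zeta = \tau$ and $\alpha = \rho$, that is, $z = \tau^q$ and $\rho \in \mathbb{F}_q$. By (\ref{eParam}) the point $x$ lies on a special curve, contrary to our assumption.
\end{proof}

\begin{lemma}
We have $M \to \infty$.
\end{lemma}

\begin{proof}
Suppose that $M$ is bounded. Since $qH(\alpha) \leq 2M$, the function $\alpha$ is constant and $T$ is empty. By Lemma \ref{lCount} all $m_i$ and $n_i$ are bounded, and $m_i > 0$ if and only if $n_i > 0$. Any two pairs $(m_i, n_i)$, taken at any two places, have determinant divisible by $N$, so they are proportional. Thus all pairs are multiples of one pair $(a, b)$ of coprime positive integers. Then $(\zeta - \alpha_i)^a(\tau - \rho_i)^{-b}$ has no zeros or poles and is constant. This contradicts Lemma \ref{lSpecial}.
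\end{proof}

We can now speak of small functions. Note that $\alpha$ is small. Let $E$ consist of $T$, the zeros and poles of $dt$, and the places $P \notin T$ with $\max(m(P), n(P)) \geq \sqrt{N}$. Then $|E| = o(M)$ by Lemma \ref{lCount}. For $P \notin E$, part 1) of that lemma shows that $m_i > 0$ if and only if $n_i > 0$. For $1 \leq i \leq 4$ let
\[
G_i = \{P \notin E : m_i > 0\}.
\]
By part 3) the union of the $G_i$ has at least $M - o(M)$ elements. The pairs $(m(P), n(P))$ at two places of this union have a determinant that is divisible by $N$ and less than $N$ in absolute value. So all these pairs lie on one line through the origin. Let $(a, b)$ be the smallest pair of positive integers on this line with
\[
a + bq \equiv 0 \bmod N.
\]
Every pair $(m(P), n(P))$ with $P \in G_1 \cup \dots \cup G_4$ is an integer multiple of $(a, b)$. Since $x$ is a counterexample, we have $(a, b) \neq (1, 1)$.

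Put $h = H(\zeta)$. We have
\begin{align}
\label{eUpper}
\sum_{P \in G_i} n(P) \leq h + o(M) \qquad (1 \leq i \leq 4),
\end{align}
so $M \ll h \ll M$.

\begin{lemma}
\label{lPairs}
1) For at least three of the four subsets $I \subseteq \{1, 2, 3, 4\}$ of size three, the set $\bigcup_{i \in I} G_i$ contains at least $h - o(M)$ places with $p \nmid n(P)$. \\
2) We have $a \leq 2$, $b \leq 3$ and $p \nmid ab$.
\end{lemma}

\begin{proof}
If $\zeta \notin K^p$, then Mason's inequality for $\zeta$ gives the assertion in 1) for $I = \{1, 2, 4\}$. Otherwise $\zeta/\alpha \notin K^p$, and we get it for $I = \{1, 3, 4\}$. So it holds for one of these two subsets, and by symmetry for one of any two subsets. This proves 1). Together with (\ref{eUpper}) it gives $b \leq 3$ and $p \nmid b$. In the same way, parts 2) and 3) of Lemma \ref{lCount} give $a \leq 2$ and $p \nmid a$.
\end{proof}

\begin{lemma}
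We have $b \neq 3$.
\end{lemma}

\begin{proof}
Suppose that $b = 3$, so $p \neq 3$. By (\ref{eUpper}) and Lemma \ref{lPairs}, each $G_i$ contains $h/3 - o(M)$ places with $n(P) = 3$. After permuting the coordinates we may assume that $\zeta' \neq 0$. Consider
\[
\Omega = \frac{(\zeta')^3}{\zeta^2(\zeta - 1)^2} \neq 0.
\]
Outside $E$ all zeros and poles of $\zeta$ and $\zeta - 1$ have order at least $3$. So by (\ref{eDer}) the function $\Omega$ is regular outside $E$, and $\ord_P \Omega \geq -3 - 3\ord_P dt$ at every place. Hence $\Omega$ is small.

At every $P \in G_3$ we have $\zeta(P) = \alpha(P)$ and $\zeta'(P) = \alpha'(P)$. So the small function $(\alpha')^3 - \Omega \alpha^2(\alpha - 1)^2$ vanishes on $G_3$ and is therefore zero. It follows that $\alpha' \neq 0$ and
\[
(\zeta')^3 - (\alpha')^3 = \Omega \left(\zeta^2(\zeta - 1)^2 - \alpha^2(\alpha - 1)^2\right).
\]
Since $\alpha'$ is small, there is $P \in G_3$ with $n(P) = 3$ and $\alpha'(P) \neq 0$. At this place the left-hand side has order $2$ and the right-hand side has order at least $3$, a contradiction.
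\end{proof}

We are left with the pairs $(a, b) = (2, 2), (2, 1), (1, 2)$. In particular $p \neq 2$. The last two pairs will both lead to a relation of Poncelet type between two conics, which we treat first.

\begin{lemma}
\label{lPoncelet}
Let $(f, \beta, y, \gamma) = (\tau, \rho, \zeta, \alpha)$ if $(a, b) = (2, 1)$, and let $(f, \beta, y, \gamma) = (\zeta, \alpha, \tau, \rho)$ if $(a, b) = (1, 2)$. In either case, suppose that $f_0 \in K$ satisfies
\begin{align}
\label{ePoncelet}
\frac{(f - \beta_i)(f_0 - \beta_i)}{\beta_i^\ast} = \frac{(y - \gamma_i)^2}{\gamma_i^\ast} \qquad (i = 1, 2, 3).
\end{align}
Then $\alpha$ and $f_0$ are constant.
\end{lemma}

\begin{proof}
Let $P \notin T$. In the first case $q \equiv -2 \bmod N$, so $N \mid 2n_i - m_i$ for $1 \leq i \leq 4$ by Lemma \ref{lCount}. In the second case $2q \equiv -1 \bmod N$, so $N \mid 2m_i - n_i$. In both cases (\ref{ePoncelet}) shows that $N \mid \ord_P(f_0 - \beta_i)$. Lemma \ref{lPowers}, applied to $f_0$ and $f_0/\beta$, shows that
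\[
\Pi = f_0(f_0 - 1)(f_0 - \beta)
\]
has $O((|T| + 1)/N)$ distinct zeros and poles outside $T$. If $\alpha$ is constant, then $T$ is empty and Lemma \ref{lPowers} shows that $f_0$ is constant.

Suppose that $\alpha$ is not constant. Put $c_i = 1/(\gamma_i^\ast(f_0 - \beta_i))$. By (\ref{eLagrange}) and (\ref{ePoncelet}) we have $\sum c_i(y - \gamma_i)^2 = 0$. Using $\gamma_i^\ast \gamma_j^\ast = -(\gamma_i - \gamma_j)^2 \gamma_l^\ast$, we obtain
\[
\Big(\sum_i c_i(y - \gamma_i)\Big)^2 = -\sum_{i < j} c_i c_j(\gamma_i - \gamma_j)^2 = \frac{1}{\Pi} \sum_l \frac{f_0 - \beta_l}{\gamma_l^\ast} = \frac{\gamma - \beta}{\gamma(\gamma - 1)\Pi}.
\]
Since $\gamma - \beta = \pm(\alpha^q - \alpha)$, every place outside $T$ at which $\alpha^q - \alpha$ has odd order is a zero or pole of $\Pi$.

Write $\alpha = \alpha_0^{p^s}$ with $\alpha_0 \notin K^p$. Then $|T| \leq 3H(\alpha_0)$. By Lemma \ref{lMason}, the product of the $\alpha_0 - c$ over $c \in \mathbb{F}_q \setminus \{0, 1\}$ has at least $(q - 6)H(\alpha_0) - 4g$ simple zeros. They lie outside $T$, and $\alpha^q - \alpha$ has the odd order $p^s$ at each of them. Hence $(q - 6)H(\alpha_0) - 4g \ll H(\alpha_0)/N$. This is absurd, because $q \to \infty$.
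\end{proof}

If $(a, b) = (1, 2)$, then $n(P)$ equals $2$ or is at least $4$ on the sets $G_i$. So (\ref{eUpper}) and Lemma \ref{lPairs} give at least $h/2 - o(M)$ places with $n(P) = 2$. In this case we permute the coordinates so that
\begin{align}
\label{eOrder}
G_3 \text{ contains } \gg M \text{ places with } (m(P), n(P)) = (1, 2).
\end{align}

In all three cases the function $w_i = (\zeta - \alpha_i)^a(\tau - \rho_i)^{-b}$ has no zeros or poles outside $E$. By (\ref{eDer}) its logarithmic derivative
\[
\theta_i = w_i'/w_i = a\mu_i - b\lambda_i
\]
is small, and it is regular outside $E$. Define
\[
L_i(X) = a\alpha_i' + \theta_i(X - \alpha_i) \in \KK_0[X], \qquad \psi_i = a\zeta' - L_i(\zeta) = b(\zeta - \alpha_i)\lambda_i.
\]
We will distinguish cases according to whether
\begin{align}
\label{eDeg}
L_j(\alpha_i) = L_l(\alpha_i) \quad \text{for all permutations } (i, j, l).
\end{align}

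\begin{lemma}
\label{la2}
If $a = 2$, then $\rho$ is small and (\ref{eDeg}) holds.
\end{lemma}

\begin{proof}
We have $\sum |G_i| \geq M - o(M)$, and $m(P) \geq 2$ on each $G_i$. So $\rho$ is small by part 2) of Lemma \ref{lCount}. The $\lambda_i$ are proportional to the products $(\tau - \rho_j)(\tau - \rho_l)$, and these form a basis of the polynomials in $\tau$ of degree at most $2$ over $\KK_0$. Hence $M = 2H(\tau) + o(M)$. It follows that $|G_i| \leq M/4 + o(M)$ for $1 \leq i \leq 4$, and therefore $|G_i| \geq M/4 - o(M)$.

Let $i \leq 3$ and $P \in G_i$. Then $\tau'(P) = 0$, so $\psi_j$ and $\psi_l$ vanish at $P$. Since $\zeta(P) = \alpha_i(P)$, the small function $L_j(\alpha_i) - L_l(\alpha_i)$ vanishes at $P$. Hence it is zero.
\end{proof}

\begin{lemma}
\label{lDeg}
The equations (\ref{eDeg}) do not all hold.
\end{lemma}

\begin{proof}
Suppose that they do. Written out, they are
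\[
\alpha\theta_1 = (\alpha - 1)\theta_2, \qquad -\theta_2 = a\alpha' - \alpha\theta_3, \qquad \theta_1 = a\alpha' + (1 - \alpha)\theta_3.
\]
Since $p \neq 2$, this system has the unique solution $2\theta_i = a(\alpha_i^\ast)'/\alpha_i^\ast$. By Lemma \ref{lSpecial} we must have $\alpha' \neq 0$. Put $e = 2b/a \in \{1, 2, 4\}$ and
\[
c_i = \frac{(\zeta - \alpha_i)^2}{\alpha_i^\ast(\tau - \rho_i)^e}.
\]
Then $c_i' = 0$, so $c_i \in K^p$. By (\ref{eLagrange}) we have $\sum c_i(\tau - \rho_i)^e = 1$. The function $\tau$ has degree $p$ over $K^p$. So if $e < p$, then $\sum c_i(X - \rho_i)^e = 1$ identically in $X$.

\emph{The case $e = 1$.} Here $(a, b) = (2, 1)$. By (\ref{eSolve}) we have $c_i = (f_0 - \rho_i)/\rho_i^\ast$ for some $f_0 \in K$. This is (\ref{ePoncelet}), so $\alpha$ is constant, a contradiction.

\emph{The case $e = 2$.} Here $a = 2$, so $\rho$ is small. Comparing coefficients gives $c_i = 1/\rho_i^\ast$. For $i = 1, 2$ this says that $\zeta = r\tau$ and $\zeta - 1 = \tilde r(\tau - 1)$, where $r^2 = \alpha/\rho$ and $\tilde r^2 = (\alpha - 1)/(\rho - 1)$. Thus $r$ and $\tilde r$ are small and $(r - \tilde r)\tau = 1 - \tilde r$. Since $\tau$ is not small, we get $r = \tilde r = 1$. Then $\alpha = \rho$, contrary to $\alpha' \neq 0$.

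\emph{The case $e = 4$ and $p \geq 5$.} The coefficients of $X^4, X^3, X^2$ give $\sum c_i = \sum c_i\rho_i = \sum c_i\rho_i^2 = 0$. So all $c_i$ vanish, which is absurd.

\emph{The case $e = 4$ and $p = 3$.} Here $(a, b) = (1, 2)$. The functions $c_i(\tau - \rho_i)^3$ lie in $K^3$, while $\tau \notin K^3$. So (\ref{eSolve}) gives $\tau_1 \in K$ with $c_i(\tau - \rho_i)^3 = (\tau_1^3 - \rho_i)/\rho_i^\ast$. Write $\rho = \sigma^3$ and note that $\sigma' = 0$, as $q \geq 9$. Taking cube roots, we get
\[
\tau_1 - \sigma_i = y_i(\tau - \rho_i), \qquad y_i^3 = c_i\rho_i^\ast = w_i^2 \rho_i^\ast/\alpha_i^\ast.
\]
The $y_i$ have no zeros or poles outside $E$. So $\eta_i = y_i'/y_i$ is small, and
\[
\frac{\tau_1'}{\tau_1 - \sigma_i} = \eta_i + \lambda_i.
\]
Let $P$ be a place as in (\ref{eOrder}). Then $\tau - \rho$ and $\tau_1 - \sigma$ have simple zeros at $P$, so $\tau'(P)$ and $\tau_1'(P)$ are non-zero. Moreover $\zeta - \alpha$ has a double zero. For $i = 1, 2$ we therefore have at $P$
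\[
\lambda_i = \frac{\mu_i - \theta_i}{2} = \frac{\alpha'}{4(\alpha - \alpha_i)} = \frac{\alpha'}{\alpha - \alpha_i}.
\]
Define the small functions $\kappa_i = \eta_i + \alpha'/(\alpha - \alpha_i)$ for $i = 1, 2$. They do not vanish at $P$, and at $P$ we have
\[
\frac{\alpha - 1}{\alpha} = \frac{\lambda_1}{\lambda_2} = \frac{\rho - 1}{\rho} = \left(\frac{\sigma - 1}{\sigma}\right)^3 = \left(\frac{\kappa_1}{\kappa_2}\right)^3.
\]
The two outer terms are small and agree at $\gg M$ places, so they are equal. Hence $\alpha \in K^3$, contrary to $\alpha' \neq 0$.
\end{proof}

By Lemmas \ref{la2} and \ref{lDeg}, only $(a, b) = (1, 2)$ remains, so $\mu_i = \theta_i + 2\lambda_i$. Put $\Lambda = \tau''/\tau'$. Since $\rho' = 0$, the $\lambda_i$ satisfy the common Riccati equation
\begin{align}
\label{eRiccati}
\lambda_i' + \lambda_i^2 = \Lambda\lambda_i.
\end{align}

\begin{lemma}
\label{lElliptic}
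We have $\alpha' = 0$, and there is a small function $\Omega \neq 0$ with
\[
(\zeta')^2 = \Omega \, \zeta(\zeta - 1)(\zeta - \alpha).
\]
\end{lemma}

\begin{proof}
We differentiate both expressions in $\psi_i = \zeta' - L_i(\zeta) = 2(\zeta - \alpha_i)\lambda_i$. By (\ref{eRiccati}) the second gives $\psi_i'/\psi_i = \Lambda + \theta_i + \lambda_i$. Comparing with the first, we find
\[
\zeta'' - \Lambda\psi_i = \frac{\psi_i^2}{2(\zeta - \alpha_i)} + r_i(\zeta, \zeta'),
\]
where $r_i \in \KK_0[X, Y]$ has degree at most $1$. Multiply by $\psi_l - \psi_j = L_j(\zeta) - L_l(\zeta)$ and sum over the cyclic permutations $(i, j, l)$. The left-hand sides cancel. We are left with an equation for $\zeta'$ over $\KK_0(\zeta)$ of degree at most $2$, in which $(\zeta')^2$ has the coefficient
\[
\frac{1}{2} \sum \frac{L_j(\zeta) - L_l(\zeta)}{\zeta - \alpha_i}.
\]
This coefficient is non-zero, because $\zeta$ is transcendental over $\KK_0$ and one of the equations (\ref{eDeg}) fails. Hence $\zeta' = R + W$ with $R, W^2 \in \KK_0(\zeta)$, where either $W = 0$ or $R - W$ is the conjugate of $\zeta'$.

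Outside $E$, all zeros and poles of $\zeta - \alpha_i$ have order at least $2$. It follows from (\ref{eDer}) that each of the functions
\[
(\zeta')^2, \qquad \frac{(\zeta' - \alpha_i')^2}{\zeta - \alpha_i} \quad (i = 1, 2, 3)
\]
has pole divisor at most $3(\zeta)_\infty + D$ with $D \geq 0$ of degree $o(M)$. So Lemma \ref{lMalmquist} applies to them. For every valuation $v$ of $\KK_0(\zeta, \zeta')$ that is trivial on $\KK_0$ we obtain
\[
v(R \pm W) \geq \tfrac{3}{2}\min(0, v(\zeta)), \qquad \text{and} \qquad v(R \pm W - \alpha_i') > 0 \ \text{ if } v(\zeta - \alpha_i) > 0.
\]
Therefore $R$ and $W^2$ are polynomials in $\zeta$ of degree at most $1$ and $3$ respectively, and both $R - \alpha_i'$ and $W^2$ vanish at $\zeta = \alpha_i$. The cases $i = 1, 2$ give $R = 0$, and then $i = 3$ gives $\alpha' = 0$. Finally, $\alpha' = 0$ implies that $W = \zeta' \neq 0$.
\end{proof}

We can now finish the proof. Put $\kappa = \Omega'/(2\Omega)$. Lemma \ref{lElliptic} gives
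\[
\mu_j\mu_l = \Omega(\zeta - \alpha_i), \qquad \mu_i' = \kappa\mu_i + \tfrac{1}{2}\mu_i(\mu_j + \mu_l - \mu_i).
\]
Substituting $2\lambda_i = \mu_i - \theta_i$ in (\ref{eRiccati}), we get
\begin{align}
\label{eLambda}
\Lambda(\mu_i - \theta_i) = (\kappa - \theta_i)\mu_i + \tfrac{1}{2}\Omega(2\zeta - \alpha_j - \alpha_l) + \tfrac{1}{2}\theta_i^2 - \theta_i'.
\end{align}
Thus $\Lambda$ lies in $\KK_0(\zeta, \zeta')$, which is an elliptic function field over $\KK_0$. At the place of this field above $\zeta = \alpha_i$, the function $\mu_i$ has a pole and $\mu_j$ vanishes. Equation (\ref{eLambda}) shows that $\Lambda$ takes the value $\kappa - \theta_i$ there. Evaluating (\ref{eLambda}) for the index $j$ at the same place then gives
\[
(\theta_i - \kappa)\theta_j = \tfrac{1}{2}\Omega(\alpha_i - \alpha_l) + \tfrac{1}{2}\theta_j^2 - \theta_j'.
\]
Subtracting the same equation with $i$ and $l$ interchanged, we find the first of the two identities
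\begin{align}
\label{eTheta}
(\theta_i - \theta_l)\theta_j = \Omega(\alpha_i - \alpha_l), \qquad (\mu_i - \mu_l)\mu_j = \Omega(\alpha_i - \alpha_l).
\end{align}
The second follows from the formula for $\mu_j\mu_l$. By the first identity, all $\theta_j$ are non-zero and there is $\zeta_0 \in K$ with $\theta_j\theta_l = \Omega(\zeta_0 - \alpha_i)$ for all $i$. The two identities together give
\[
2(\lambda_i - \lambda_l) = \Omega(\alpha_i - \alpha_l)\left(\frac{1}{\mu_j} - \frac{1}{\theta_j}\right) = -\Omega(\alpha_i - \alpha_l)\frac{2\lambda_j}{\mu_j\theta_j}.
\]
Since $\lambda_i = \tau'/(\tau - \rho_i)$, this becomes
\[
\mu_j\theta_j = -\Omega \, \frac{\alpha_i - \alpha_l}{\rho_i - \rho_l} \cdot \frac{(\tau - \rho_i)(\tau - \rho_l)}{\tau - \rho_j}.
\]
We multiply this by the same equation with $j$ and $l$ interchanged. The result is
\[
\frac{(\zeta - \alpha_i)(\zeta_0 - \alpha_i)}{\alpha_i^\ast} = \frac{(\tau - \rho_i)^2}{\rho_i^\ast} \qquad (i = 1, 2, 3).
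\]
By Lemma \ref{lPoncelet}, both $\alpha$ and $\zeta_0$ are constant. Taking logarithmic derivatives, we get $\mu_i = 2\lambda_i$ for all $i$. This contradicts Lemma \ref{lSpecial}, and Theorem \ref{tSep} follows.

\section{Proof of Theorem \ref{tMain}}
\label{sMain}
We first compute the genus of a special curve. By (\ref{eTau}), the parameter $\tau$ in (\ref{eSpecial}) lies in the function field of the curve. So this field is obtained from $k(\tau)$ by adjoining $N$-th roots of $\tau^{q + 1}$, $(\tau - 1)^{q + 1}$ and $(\tau - \rho)^{q + 1}$. Equivalently, we adjoin $\delta$-th roots of $\tau$, $\tau - 1$ and $\tau - \rho$. This extension has degree $\delta^3$. It is tamely ramified with index $\delta$ above $0, 1, \rho, \infty$ and unramified elsewhere. By the Riemann--Hurwitz formula its genus is $1 + \delta^2(\delta - 2)$.

In particular a special curve is rational only if $N \mid q + 1$. In that case (\ref{eSpecial}) with $\tau = t$ gives a solution as in Corollary \ref{cKP}. Together with Theorem \ref{tSep} this proves the corollary.

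Now take $N_0(g) = \max(N_1(g), 6g + 7)$, and let $N$ be as in Theorem \ref{tMain}. By the theorem of Shioda and Katsura, $N$ divides no number $q + 1$. Let $K$ be the function field of the given curve. We consider all points $x \in F_N(K)$ whose coordinate ratios generate $K$ over $k$. We show by induction on $H(x)$ that $x$ is the image, under a composition of partial Frobenius maps, of a point in $F_N(K)$ on a standard line or a special curve. The coordinate ratios of that point then also generate $K$, which gives the birationality in the theorem.

Suppose first that two coordinates are linearly dependent over $k$, say $x_1 = cx_2$. Then $(1 + c^N)x_2^N + x_3^N + x_4^N = 0$. If $1 + c^N \neq 0$, then $x$ is constant by Lemma \ref{lPowers}, which is impossible. So $c^N = -1$ and $x$ lies on a standard line.

We may thus assume that all ratios $x_i/x_j$ with $i \neq j$ are defined and non-constant. If none of them lies in $K^p$, then $x$ lies on a special curve by Theorem \ref{tSep}. Otherwise we may assume that $x_1/x_2 = y^q$ with $q > 1$ and $y \notin K^p$. Put $\tilde y = x_3/x_4$. Then
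\begin{align}
\label{eDescent}
(1 + y^N)^q = -(x_4/x_2)^N (1 + \tilde y^N).
\end{align}
If $\tilde y \in K^p$, then (\ref{eDescent}) shows that all coordinate ratios lie in $K^p$, and they cannot generate $K$. So $\tilde y \notin K^p$.

Let $\nu_P \geq 0$ and $\tilde\nu_P \geq 0$ be the orders of vanishing of $1 + y^N$ and $1 + \tilde y^N$ at $P$. The poles of these two functions have order divisible by $N$, so (\ref{eDescent}) gives $q\nu_P \equiv \tilde\nu_P \bmod N$. We claim that $\nu_P = \tilde\nu_P = 1$ for some $P$. Suppose that $H(y) \geq H(\tilde y)$; the other case is the same with the roles reversed. By Lemma \ref{lMason} there are at least $(N - 4)H(y) - 4g$ places with $\nu_P = 1$. All of them have $\tilde\nu_P > 0$, and at most $2H(y) + 2g$ of them have $\tilde\nu_P > 1$. Since $N > 6g + 6$, the claim follows.

Therefore $q \equiv 1 \bmod N$, so $q = Q^s$ for some $s \geq 1$. Define
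\[
\tilde x = \left(y : 1 : \frac{x_3}{x_2}(1 + y^N)^{(1 - q)/N} : \frac{x_4}{x_2}(1 + y^N)^{(1 - q)/N}\right).
\]
By (\ref{eDescent}) we have $\tilde x \in F_N(K)$. Moreover $\phi_{12}^s(\tilde x) = x$, so the coordinate ratios of $\tilde x$ generate $K$. To compare heights, divide the $N$-th powers of the coordinates by the sum of the first two of them. This gives
\[
N H(x) = \sum_P \max(q\nu_P, \tilde\nu_P), \qquad N H(\tilde x) = \sum_P \max(\nu_P, \tilde\nu_P).
\]
The place with $\nu_P = \tilde\nu_P = 1$ shows that $H(\tilde x) < H(x)$. Applying the induction hypothesis to $\tilde x$ proves Theorem \ref{tMain}.

\end{document}
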